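\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def \Q {\mathbb Q}
\def \ga {\mathfrak a}
\def \gt {\mathfrak t}
\def \kv {\mathfrak {kv}}
\def \grt {\mathfrak {grt}_1}
\def \sder {\mathfrak {sder}}
\def \CC {\mathcal C}
\def \CH {\mathcal H}
\def \CM {\mathcal M}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{proposition-definition}[theorem]{Proposition and Definition}

\begin{document}

\title[Exotic Kashiwara-Vergne solutions]{Products of several
exponentials:\\ Exotic Kashiwara-Vergne solutions and moduli of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kashiwara-Vergne equations for a product of $n$ exponentials have
solutions assembled from Drinfeld associators. We show that for $n\geq4$
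there are other solutions. Modulo braids, for many variables and in high
degree, almost all solutions are of this other kind. They are governed by
the cohomology of the moduli spaces $\CM_{g,m}$ in their virtual
cohomological dimension. In return, we prove that this cohomology is
non-zero in every genus $g\geq2$ once $m\geq 2g+3$. The conjecture of
Alekseev and Torossian, which concerns $n=2$, is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Much of invariant analysis on a Lie group rests on replacing the product of
exponentials by the sum of their arguments. Kashiwara and Vergne \cite{KV}
proposed to do this by a universal change of variables, which moves each
argument inside its adjoint orbit and has a prescribed Jacobian. Their
conditions on this change of variables are known as the Kashiwara-Vergne
equations. The main consequence they had in view, on the convolution of
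invariant distributions, was obtained by Andler, Sahi and Torossian
\cite{AST} by means of Kontsevich's graphs. The equations themselves were
then solved by Alekseev and Meinrenken \cite{AM}.

Attention has since turned to describing all the solutions. Alekseev and
Torossian \cite{AT} constructed one from each Drinfeld associator, and
conjectured that essentially no others exist. The associators are now well
understood, since the Deligne-Drinfeld conjecture has been proved
\cite{OAI,Wi}. The Alekseev-Torossian conjecture has been checked up to
degree $29$ \cite{NW1} and translated into a statement on multiple zeta
values \cite{KM}. The equations make sense for a product of any number $n$
of exponentials \cite{AKKN}, and the same question arises for each $n$.

We have not been able to decide the case $n=2$, nor the case $n=3$. In this
paper we answer the question negatively for all $n\geq4$, we identify where
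the additional solutions come from, and we count them to leading order in
$n$.

Here is the precise setting. A solution is an automorphism $F$ of the
completed free Lie algebra on $x_1,\dots,x_n$ which conjugates each $x_i$,
sends $x_1+\dots+x_n$ to $Z=\log(e^{x_1}\cdots e^{x_n})$, and has
logarithmic Jacobian
\[ \tr\big(f(x_1)+\dots+f(x_n)-f(Z)\big) \]
for some series $f$. The solutions with a given $f$ form a principal
homogeneous space under a pro-unipotent group \cite{AT,AKKN}. Its graded Lie
algebra $\kv_n$ consists of the special derivations with zero divergence.
Thus the problem is to describe $\kv_n$.

Two kinds of elements are known. First, $\kv_n$ contains the infinitesimal
braid Lie algebra $\gt_n$. Second, one may multiply the exponentials two at
a time, and change the associator used at any one step. This gives elements
$\nu(\psi)^{I,J}$, where $\psi$ lies in the Grothendieck-Teichm\"uller Lie
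algebra $\grt$ and $I,J$ are disjoint sets of indices (see Section 2). We
write $\ga_n$ for the Lie subalgebra of $\kv_n$ generated by both kinds. The
Alekseev-Torossian conjecture says that $\ga_2=\kv_2$. A subscript $k$
denotes the component of weight $k$.

\begin{theorem}[Exotic solutions]\label{main}
1. For every $n\geq4$ we have $\ga_n\neq\kv_n$, already in weight $5$.

\noindent 2. For fixed $k\geq5$, the dimension of $(\kv_n/\gt_n)_k$ is a
polynomial in $n$ of degree exactly $k-1$. The limit
\[ \rho_k=\lim_{n\to\infty}
\frac{\dim(\ga_n/\gt_n)_k}{\dim(\kv_n/\gt_n)_k} \]
exists, and $\rho_k\leq k^{-\log2+o(1)}$ as $k\to\infty$. In particular
$\rho_k$ tends to $0$.
\end{theorem}

The first statement follows from an explicit formula, given in
(\ref{=example}). For the second we use the moduli space $\CM_{g,m}$ of
curves of genus $g\geq1$ with $m\geq1$ marked points. By a theorem of Harer
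\cite{Ha}, its virtual cohomological dimension is $4g-4+m$. Put
\begin{equation}
\CH_{g,m}=W_0H_c^{2g-2+m}(\CM_{g,m};\Q)\otimes\sgn ,\qquad
\CH_g(V)=\bigoplus_{m\geq1}\CH_{g,m}\otimes_{S_m}V^{\otimes m}.
\end{equation}
Up to the sign twist, $\CH_{g,m}$ is dual to the top weight quotient of
$H^{4g-4+m}(\CM_{g,m};\Q)$. Let $V_n$ be the vector space with basis
$x_1,\dots,x_n$. An element of $\CH_g(V_n)$ is called {\em squarefree} if it
has degree at most one in each $x_i$. The part of $\CH_g(V_m)$ of degree
exactly one in each $x_i$ is a copy of $\CH_{g,m}$.

\begin{theorem}\label{symbol}
There are a filtration $\kv_n=F^2\supset F^3\supset\cdots$ with
intersection $\gt_n$, and injective linear maps
\[ s_g:F^g/F^{g+1}\longrightarrow\CH_g(V_n) \]
sending weight $k$ to degree $m=k+1-g$. The image of $s_g$ contains all
squarefree elements.
\end{theorem}

This is proved in Section 4. The leading term in $n$ of
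$\dim(\kv_n/\gt_n)_k$ turns out to be $\binom n{k-1}\dim\CH_{2,k-1}$, so
that it remains to study genus two. In Section 5 we obtain the following,
and deduce Theorem \ref{main} from it.

\begin{theorem}\label{genus-two}
1. The space $\CH_{2,m}$ is non-zero for $m\geq4$, and
\[ \dim\CH_{2,m}\geq(m-1)!\;m^{\log2-o(1)}\qquad(m\to\infty). \]

\noindent 2. The subspace $s_2(\ga_m)\cap\CH_{2,m}$ has dimension at most
$(m-1)!\,(1+\frac12\log m)$.
\end{theorem}

Theorem \ref{symbol} can also be read in the other direction. For $m=1$ and
$g\geq2$, the group $H^{4g-4+m}(\CM_{g,m};\Q)$ is known to vanish
\cite{CFP,MSS}. For general $m$, the Kashiwara-Vergne equations give the
following, which is also proved in Section 4.

\begin{theorem}\label{moduli}
Let $g\geq2$ and $m\geq1$.

\noindent 1. If $g\geq\binom{m-1}2$, then $\CH_{g,m}=0$.

\noindent 2. We have $\CH_{g,2g+3}\neq0$, and
$H^{4g-4+m}(\CM_{g,m};\Q)\neq0$ for all $m\geq2g+3$.
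\end{theorem}

Our method owes much to earlier work. The relation between the divergence
and the number of loops of a graph is due to \v Severa and Willwacher
\cite{SW}, and the resulting filtration was studied by Felder \cite{Fe1}.
Theorem \ref{symbol} is a short deduction from this, from Harer's theorem,
and from the work of Chan, Galatius and Payne \cite{CGP}. Similar higher
loop invariants have been used for the Johnson cokernel of surfaces of large
genus \cite{KS,NW2}. Proposition \ref{depth} below carries over to all
depths part of a comparison made by Felder in depth two \cite{Fe2}. In genus
two we start from the models of \cite{BCGY,GH}, where $\CH_{2,m}$ is
computed for small $m$ and a first super-exponential lower bound is given.
To our knowledge, Theorems \ref{main} and \ref{moduli} and the two estimates
of Theorem \ref{genus-two} are new.

\section{Preliminaries}

All vector spaces are over $\Q$. We regard the free Lie algebra $L_n$ on
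$V_n$ as a subspace of the tensor algebra, and write $\tr$ for the
projection of the tensor algebra onto cyclic words. The standard facts
recalled in this section can be found in \cite{AT,Dr}.

\subsection{Special derivations}
A {\em special derivation} of weight $k\geq1$ is a tuple
$u=(a_1,\dots,a_n)$ of elements of degree $k$ of $L_n$ such that
$\sum[x_i,a_i]=0$. For $k=1$ we also ask that $a_i$ should not involve
$x_i$. The tuple acts on $L_n$ by $u(x_i)=[x_i,a_i]$. These tuples span a
graded Lie algebra $\sder_n$, in which the $i$-th entry of $[u,u']$ is
\begin{equation}\label{=bracket}
u(a'_i)-u'(a_i)+[a_i,a'_i].
\end{equation}
Writing $a=\sum_i(\partial_ia)x_i$, one defines
\begin{equation}
\dv u=\sum_i\tr(x_i\,\partial_ia_i),\qquad
\kv_n=\{u\in\sder_n:\dv u=0\}.
\end{equation}

We attach to $u$ the tensor $P_u=\sum x_ia_i$, and denote by $P_u[W]$ the
coefficient of a word $W$ in it. The condition $\sum[x_i,a_i]=0$ means that
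$P_u$ is invariant under cyclic rotation of words. The {\em order} of
$u\neq0$ is the least number of occurrences of the last letter $x_n$ in a
word of $P_u$. By cyclic invariance, the part of $P_u$ of degree $e\geq1$ in
$x_n$ vanishes exactly when the part of $a_n$ of degree $e-1$ does.

\subsection{Substitutions and supports}
Let $I_1,\dots,I_n$ be disjoint, possibly empty, subsets of
$\{1,\dots,N\}$. Replacing $x_i$ by $\sum_{j\in I_i}x_j$ in $P_u$ defines a
homomorphism $u\mapsto u^{I_1,\dots,I_n}$ from $\sder_n$ to $\sder_N$, which
commutes with the divergence. We call such a map a {\em substitution}.

We say that $u$ has {\em support} $S$ if the set of letters of every word of
$P_u$ is $\{x_i:i\in S\}$. The space $\sder_n$ is the direct sum of its
components with given support. The corresponding projections are polynomials
in the substitutions which set one letter equal to $0$.

\subsection{Braids and associators}
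For $i\neq j$, let $t_{ij}$ be the tuple with $a_i=x_j$, $a_j=x_i$ and all
other entries zero. The $t_{ij}$ generate the subalgebra $\gt_n$ of $\kv_n$.
It is the sum of $\gt_{n-1}$ and of the subalgebra generated by
$t_{1n},\dots,t_{n-1,n}$.

\begin{lemma}\label{order}
1. A non-zero element of $\gt_n$ has order at most $1$.

\noindent 2. If $u\in\sder_n$ has full support, there is $t\in\gt_n$ with
full support such that $u-t$ is zero or has order at least $2$.
\end{lemma}

\begin{proof}
For a Lie polynomial $\phi$, put $t_\phi=\phi(t_{1n},\dots,t_{n-1,n})$. The
$t_{in}$ act by zero modulo $x_n$. Hence, by (\ref{=bracket}), the last
entry of $t_\phi$ is $\phi(x_1,\dots,x_{n-1})$ modulo $x_n$. An element of
$\gt_n$ has the form $t'+t_\phi$ with $t'\in\gt_{n-1}$. If its parts of
degree $0$ and $1$ in $x_n$ vanish, then $t'=0$ and $\phi=0$. For the second
statement, take $t=t_\phi$ with $\phi=a_n|_{x_n=0}$.
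\end{proof}

For $n=2$ we call the letters $x,y$. We need the following results of
\cite[Section 4]{AT}. The map
\[ \nu(\psi)=\big(\psi(-x-y,x),\,\psi(-x-y,y)\big) \]
is an injective homomorphism from $\grt$ to $\sder_2$. It sends commutators
to $\kv_2$, and $u=\nu(\psi)$ satisfies
\begin{equation}\label{=pentagon}
u^{2,3}-u^{12,3}+u^{1,23}-u^{1,2}\in\gt_3 .
\end{equation}
We define $\ga_n$ as the Lie algebra generated by $\gt_n$ and by all
$u^{I,J}$ with $u\in\nu(\grt)\cap\kv_2$. The families
$\gt_n\subset\ga_n\subset\kv_n$ are stable under substitutions, so they
decompose according to support.

The {\em depth} of $\psi\neq0$ is its least degree in $y$; the order of
$\nu(\psi)$ is the depth plus one. Put $e_j=(\ad x)^jy$. In weights at most
$5$, the Lie algebra $\grt$ is spanned by two elements $\sigma_3$ and
$\sigma_5$, whose parts of degree one in $y$ are $e_2$ and $e_4$.

\subsection{Derivations with one repeated letter}
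Put $w=x_4$ and $z_i=[w,x_i]$ for $i=1,2,3$. Let $Y_1=[z_2,z_3]$,
$Y_2=[z_3,z_1]$, $Y_3=[z_1,z_2]$, and
\begin{equation}\label{=example}
\omega=\Big([Y_1,w],\ [Y_2,w],\ [Y_3,w],\ \sum_{i=1}^3[x_i,Y_i]\Big).
\end{equation}

\begin{lemma}\label{example}
The tuple $\omega$ is an element of $\kv_4$ of weight $5$, which does not
belong to $\gt_4$.
\end{lemma}

\begin{proof}
By the Jacobi identity, $\sum[x_i,a_i]=\sum[z_i,Y_i]=0$. Only the last entry
contributes to the divergence, and $\partial_4Y_1=z_3x_2-z_2x_3$. With the
notation $(i|jl)=\tr(wx_iwx_jx_l)$, we find that $\dv\omega$ is the sum over
cyclic permutations of $1,2,3$ of
\[ (1|32)-(2|13)-(1|23)+(3|12). \]
This sum is zero. Finally $\omega$ is non-zero and has order $3$, so Lemma
\ref{order} applies.
\end{proof}

The degree $3$ in $w$ is the largest possible with three other letters:

\begin{lemma}\label{harmonic}
Let $r\geq1$, $e\geq2$ and $w=x_{r+1}$. Let $u\in\kv_{r+1}$ be non-zero, and
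assume that each word of $P_u$ contains $x_1,\dots,x_r$ once each and $w$
exactly $e$ times. Then $e\leq\binom r2$.
\end{lemma}

\begin{proof}
Define a linear form on the homogeneous polynomials of degree $e$ in
$v_1,\dots,v_r$ by
\[ \lambda(v_1^{i_1}\cdots v_r^{i_r})=P_u[x_1w^{i_1}\cdots x_rw^{i_r}]. \]
After renumbering the $x_i$ we may assume $\lambda\neq0$. Put
$p_l=\sum v_s^l$ and $D=\sum v_s^2\,\partial/\partial v_s$.

We have $\dv u=\sum_WP_u[wWw]\tr(wW)$. The coefficient of
$\tr(x_1w^{j_1}\cdots x_rw^{j_r})$ in this sum is
$\sum_sj_s\lambda(v_sv^j)$. Thus $\lambda(Df)=0$ for all $f$ of degree
$e-1$. Next, the derivation of the tensor algebra which sends $w$ to $1$ and
the other letters to $0$ kills the Lie polynomial $a_1$. This gives
$\sum_s(j_s+1)\lambda(v_sv^j)=0$, and by subtraction $\lambda(p_1f)=0$.

Since $[D,p_l]=l\,p_{l+1}$, it follows by induction that $\lambda$ vanishes
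on the multiples of every $p_l$, $l\geq1$. The ideal generated by the $p_l$
contains all homogeneous polynomials of degree greater than $\binom r2$.
\end{proof}

\section{General facts about the Kontsevich graph complex}

\subsection{Internally connected graphs}
We consider graphs with $n$ numbered external vertices and some unnumbered
internal vertices, of valence at least $3$. No edge joins a vertex to
itself. An end of an edge at the external vertex $i$ is called a {\em hair}
with label $x_i$. We require that there be at least one hair, and that the
space obtained by deleting the external vertices be connected. The first
Betti number of this space is the {\em loop number} of the graph.

Let $\CC(n)$ be the span of these graphs with an ordering of their edges, a
reordering acting by its sign. The degree of a graph is
\[ 1-\#\{\text{edges}\}+2\,\#\{\text{internal vertices}\}. \]
A graph with loop number $g$ and $m$ hairs has weight $g+m-1$. We write
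$\CC_g(n)$ and $\CC_{\geq g}(n)$ for the spans of the graphs with loop
number $g$ and at least $g$. The trees of degree $0$ are the trivalent ones,
and no tree has positive degree.

The differential $\delta=\delta_0+\delta'$ has degree $1$ and preserves the
weight. The part $\delta_0$ splits an internal vertex in two, in all
possible ways. The part $\delta'$ chooses $j+1\geq2$ hairs with the same
label and joins them to a new internal vertex, which carries one new hair
with that label. This raises the loop number by $j$ and lowers the number of
hairs by $j$.

There is also a bracket of degree $0$, for which $\delta$ is a derivation.
It joins in the same way a set of equally labelled hairs taken from two
graphs, with at least one hair from each. The loop number of a term is at
least the sum of the two loop numbers, with equality when exactly one hair
is taken from each graph.

Substitutions act on the labels of the hairs. They commute with $\delta$ and
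preserve the loop number.

\subsection{Cohomology}
We use the following theorem of \v Severa and Willwacher \cite{SW}, which
rests on \cite{Ko,LV}; see also \cite{Fe1}.

\begin{theorem}\label{SW}
1. We have $H^0(\CC_0(n),\delta_0)=\sder_n$, compatibly with brackets. The
$i$-th entry of the derivation attached to a trivalent tree is the sum of
the Lie monomials obtained by rooting it at a hair labelled $x_i$.

\noindent 2. The cohomology of $(\CC(n),\delta)$ is concentrated in degree
$0$. Taking the tree part identifies it with $\gt_n\subset\sder_n$.

\noindent 3. Let $T\in\CC_0(n)$ represent $u\in\sder_n$. The one-loop part
of $\delta T$ is $\delta_0$-exact if and only if $\dv u=0$.
\end{theorem}

\subsection{Graphs with a fixed loop number}

\begin{proposition}\label{vanishing}
Let $g\geq1$. Then $H^j(\CC_g(n),\delta_0)=0$ for $j\leq0$, and
$H^1(\CC_g(n),\delta_0)=\CH_g(V_n)$.
\end{proposition}

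\begin{proof}
Let $G_{g,m}\subset\CC_g(m)$ be spanned by the graphs in which each label
occurs once. As a complex for $\delta_0$, we have
$\CC_g(n)=\bigoplus_mG_{g,m}\otimes_{S_m}V_n^{\otimes m}$.

Let $\Delta_{g,m}$ be the moduli space of tropical curves of volume one. By
\cite{CGP}, $W_0H_c^i(\CM_{g,m};\Q)=\widetilde H^{i-1}(\Delta_{g,m};\Q)$, and
the locus of tropical curves having a self-loop or a vertex of positive
weight is contractible. The cellular cochain complex of $\Delta_{g,m}$
relative to this locus is $G_{g,m}\otimes\sgn$. The sign appears because our
hairs are ordered together with the other edges.

The index $i$ is the number of internal edges, and a graph with $i$ internal
edges has degree $j=i+3-2g-m$. Hence
\[ H^j(G_{g,m})=W_0H_c^{2g-3+m+j}(\CM_{g,m};\Q)\otimes\sgn . \]
By Poincar\'e duality, $H_c^{2g-3+m+j}$ is dual to $H^{4g-3+m-j}$. The
latter vanishes for $j\leq0$ by \cite{Ha}.
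\end{proof}

\subsection{Grafting}
A Lie monomial is a rooted trivalent tree, with an ordering of the two edges
above each vertex. Given $\xi\in\CH_{g,r}$ and Lie monomials
$\ell_1,\dots,\ell_r$, we graft $\ell_i$ on the $i$-th hair of a cocycle
representing $\xi$. The new vertices are trivalent, so this operation
commutes with $\delta_0$. The Jacobi identity is the coboundary of a
four-valent vertex. We therefore get a well defined multilinear map
\[ (\ell_1,\dots,\ell_r)\in L_n^r\longmapsto
\xi(\ell_1,\dots,\ell_r)\in\CH_g(V_n). \]
In particular a derivation $u$ of $L_n$ acts on $\CH_g(V_n)$, by grafting
$u(x_i)$ on each hair $x_i$ in turn. It sends $\xi(\ell_1,\dots,\ell_r)$ to
$\sum_i\xi(\ell_1,\dots,u(\ell_i),\dots,\ell_r)$.

\begin{lemma}\label{inner}
The derivations $\ad x_j$ act by zero on $\CH_g(V_n)$.
\end{lemma}

\begin{proof}
Let $\epsilon$ attach a new hair $x_j$ to each internal vertex in turn. The
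only terms which survive in $\delta_0\epsilon+\epsilon\delta_0$ are those in
which the new hair is attached at a new trivalent vertex in the middle of an
edge. An internal edge gives two such terms, one from each end, and they
have opposite signs. The terms coming from the hairs add up to the action of
$\ad x_j$, up to an overall sign.
\end{proof}

\section{The genus of a Kashiwara-Vergne derivation}

\subsection{The symbol}
A {\em lift} of $u\in\sder_n$ is an element $\hat u\in\CC(n)$ of degree $0$
whose tree part represents $u$. For $g\geq1$, let $F^g$ be the space of
those $u$ which have a lift with $\delta\hat u\in\CC_{\geq g}(n)$. By
Theorem \ref{SW}, we have $F^1=\sder_n$ and $F^2=\kv_n$. Since the loop
number is bounded in each weight, the same theorem gives
$\bigcap F^g=\gt_n$.

\begin{proposition-definition}\label{def-symbol}
Let $u\in F^g$, and let $\hat u$ be a lift with
$\delta\hat u\in\CC_{\geq g}(n)$. The $g$-loop part of $\delta\hat u$ is a
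$\delta_0$-cocycle, and its class $s_g(u)\in\CH_g(V_n)$ depends only on $u$.
It vanishes if and only if $u\in F^{g+1}$. When it does not vanish, we call
$g$ the {\em genus} of $u$ and $s_g(u)$ its {\em symbol}.
\end{proposition-definition}

\begin{proof}
The cocycle property follows from $\delta^2=0$. Let $c$ be the difference of
two such lifts. Its tree part is $\delta_0$-exact, so after subtracting a
$\delta$-coboundary we may assume that $c\in\CC_{\geq j}(n)$ with $j=1$. If
$j<g$, the $j$-loop part of $c$ is a $\delta_0$-cocycle of degree $0$. It is
exact by Proposition \ref{vanishing}, and subtracting another coboundary
increases $j$. We end with $c\in\CC_{\geq g}(n)$, and then the $g$-loop part
of $\delta c$ is $\delta_0$-exact. Thus $s_g$ is well defined, and it
vanishes on $F^{g+1}$.

Conversely, if the $g$-loop part of $\delta\hat u$ is $\delta_0c$ with
$c\in\CC_g(n)$, the lift $\hat u-c$ shows that $u\in F^{g+1}$.
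\end{proof}

Substitutions preserve $F^g$ and commute with $s_g$. The same is therefore
true of the projections onto a given support.

\subsubsection{Proof of Theorem \ref{symbol}}
Only the last assertion remains. A squarefree class in $\CH_g(V_n)$ is
represented by a $\delta_0$-cocycle $\theta$ of degree $1$, made of graphs
in which no label is repeated. For such graphs $\delta'=0$, so that
$\delta\theta=0$. By Theorem \ref{SW}, we have $\theta=\delta\hat u$ for
some $\hat u$ of degree $0$. The tree part of $\hat u$ represents an element
$u\in F^g$, and $s_g(u)$ is the class of $\theta$. \qed

\subsection{Genus and order}
The next lemma allows us to read off the genus from the derivation itself.

\begin{lemma}\label{genus-order}
Let $u\in\kv_n$ be non-zero, of weight $k$ and of order $e\geq2$. Then $u$
has a genus $g\leq e-1$, and every term of $s_g(u)$ has degree at least
$e-g$ in $x_n$. In particular, if $s_g(u)$ has a non-zero term of degree one
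in $x_n$, then $g=e-1$.
\end{lemma}

\begin{proof}
By Lemma \ref{order}, $u\notin\gt_n$, so the genus is defined.

Choose a non-zero component of $P_u$ of multidegree $(d_1,\dots,d_{n-1},e)$.
Replace each $x_i$, $i<n$, by a sum of $d_i$ new letters, and keep $x_n$ as
the last letter. There are now $N=k+2-e$ letters. Let $u'\in\kv_N$ be the
component with full support of the result. A word of $P_u$ contributes to
$u'$ only if it contains each $x_i$, $i<n$, at least $d_i$ times. As it
contains $x_n$ at least $e$ times, it then has exactly the chosen
multidegree. Thus $P_{u'}$ is the full polarization in $x_1,\dots,x_{n-1}$
of the chosen component. It is non-zero and has order $e$, so that
$u'\notin\gt_N$. The genus $g'$ of $u'$ is at least $g$. Its symbol has
degree $k+1-g'$ and involves all $N$ letters. Hence $g\leq g'\leq e-1$.

Now let $\CC'\subset\CC(n)$ be spanned by the graphs for which the loop
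number plus the number of hairs labelled $x_n$ is at least $e$. This
quantity is preserved by $\delta_0$ and is not decreased by $\delta'$, so
$\CC'$ is a subcomplex. It contains a lift of $u$ made of trees. Suppose
that $\hat u\in\CC'$ is a lift with $\delta\hat u\in\CC_{\geq j}(n)$, where
$1\leq j<g$. The $j$-loop part of $\delta\hat u$ represents $s_j(u)=0$, so
it equals $\delta_0c$, and we can take $c\in\CC'\cap\CC_j(n)$. Replacing
$\hat u$ by $\hat u-c$ increases $j$. When $j=g$, we see that $s_g(u)$ is
represented in $\CC'\cap\CC_g(n)$.
\end{proof}

\subsection{Derivations coming from associators}
We begin with the vanishing statement, which is needed to compute their
symbols.

\subsubsection{Proof of the first statement of Theorem \ref{moduli}}
Let $\theta\in\CH_{g,m}$ be non-zero. By Theorem \ref{symbol}, it is the
symbol of some $u\in\kv_m$ of weight $g+m-1$, which we may take with full
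support. Since $\sder_1=0$, we have $m\geq2$. Subtracting an element of
$\gt_m$ does not change the symbol, so by Lemma \ref{order} we may assume
that $u$ has order $e\geq2$. Lemma \ref{genus-order} gives $e=g+1$.

Each word of $P_u$ has length $g+m$, contains $x_m$ at least $g+1$ times,
and contains each of the other $m-1$ letters. Therefore Lemma \ref{harmonic}
applies with $r=m-1$, and $g+1\leq\binom{m-1}2$. \qed

\subsubsection{Genus and depth}
For $\xi\in\CH_{g,m}$ and $v\in V_n$, we write $\xi[v]$ for
$\xi(v,\dots,v)$.

\begin{proposition}\label{depth}
Let $\psi\in\grt$ be non-zero, of weight $k$, and such that $u=\nu(\psi)$
lies in $\kv_2$. The genus $g$ of $u$ is equal to the depth of $\psi$. With
$m=k+1-g$, there is a unique $S_m$-invariant $\xi\in\CH_{g,m}$ such that
\begin{equation}\label{=coboundary}
s_g(u)=\xi[x+y]-\xi[x]-\xi[y].
\end{equation}
\end{proposition}

\begin{proof}
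The order of $u$ is at least $2$, so its genus $g\geq2$ is defined. Put
$\theta(x,y)=s_g(u)$. By the vanishing statement just proved, $m\geq4$.
Since $u$ has full support, we can write in a unique way
\[ \theta(x,y)=\sum_{i=1}^{m-1}\binom mi\,
\xi_i\otimes x^{\otimes i}\otimes y^{\otimes(m-i)}, \]
with $\xi_i\in\CH_{g,m}$ invariant under $S_i\times S_{m-i}$. Applying $s_g$
to (\ref{=pentagon}) gives
\[ \theta(y,z)-\theta(x+y,z)+\theta(x,y+z)-\theta(x,y)=0. \]
For $i,j,l\geq1$, the component of multidegree $(i,j,l)$ of this identity
says that $\xi_{i+j}=\xi_i$. The common value $\xi$ of the $\xi_i$ is
invariant under all the groups $S_i\times S_{m-i}$, and these generate
$S_m$. This proves (\ref{=coboundary}).

As $\xi\neq0$, the symbol has a non-zero term of degree one in $y$. By Lemma
\ref{genus-order}, $g$ is the order of $u$ minus one, which is the depth of
$\psi$.
\end{proof}

In particular, such a $\psi$ has depth at least $2$. Every depth $g\geq2$
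occurs:

\begin{lemma}\label{all-depths}
For $g\geq2$, the element $(\ad\sigma_3)^{g-1}\sigma_5$ of $\grt$ has depth
exactly $g$.
\end{lemma}

\begin{proof}
Let $D_b$ be the derivation with $D_b(x)=0$ and $D_b(y)=[y,b]$. If the
second entry of a special derivation has least degree $d$ in $y$, the first
has degree at least $d+1$. By (\ref{=bracket}), the lowest terms of the
second entries therefore multiply according to
\[ \{b,b'\}=D_bb'-D_{b'}b+[b,b']. \]
We must show that $\{e_2,\cdot\}^{g-1}e_4\neq0$. Expanding gives
$\{e_2,e_4\}=2[e_1,e_5]+5[e_2,e_4]$.

Say that $b$ has {\em head} $x^\alpha yc$, where $c\neq0$, if every word of
$b-x^\alpha yc$ begins with fewer than $\alpha$ letters $x$. The head of
$\{e_2,e_4\}$ is $-2x^5y[x,y]$. Suppose that $b$ has head $x^\alpha yc$ with
$\alpha\geq1$. No word of $\{e_2,b\}$ begins with more than $\alpha+2$
letters $x$. Those which begin with $x^{\alpha+2}$ add up to
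$-x^{\alpha+2}yyc$ in $D_{e_2}b$, to $x^{\alpha+2}ycy$ in $-D_be_2$, and to
zero in $[e_2,b]$. Now $\ad y$ is injective on tensors of degree one in $x$.
So if $c$ has degree one in $x$, the head of $\{e_2,b\}$ is
$x^{\alpha+2}y[c,y]$, and we conclude by induction.
\end{proof}

\subsubsection{Proof of the second statement of Theorem \ref{moduli}}
The element of Lemma \ref{all-depths} is a commutator, so its image under
$\nu$ lies in $\kv_2$. It has weight $3g+2$. By Proposition \ref{depth}, it
gives a non-zero element of $\CH_{g,2g+3}$. This settles the case $m=2g+3$.

To pass from $m$ to $m+1$, let $\Gamma_m$ be the pure mapping class group of
genus $g$ with $m$ punctures, and let $d=4g-4+m$. The kernel $\pi$ of
$\Gamma_{m+1}\to\Gamma_m$ is the fundamental group of the surface with $m$
punctures, which is free. The Hochschild-Serre spectral sequence gives
\[ H^{d+1}(\Gamma_{m+1};\Q)=H^d(\Gamma_m;H^1(\pi;\Q)). \]
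Since $m\geq2$, evaluation on a loop around one puncture is an invariant
surjection $H^1(\pi;\Q)\to\Q$. The functor $H^d(\Gamma_m;\cdot)$ is right
exact on $\Q\Gamma_m$-modules. Hence $H^{d+1}(\Gamma_{m+1};\Q)$ maps onto
$H^d(\Gamma_m;\Q)$. \qed

\section{Proof of Theorems \ref{genus-two} and \ref{main}}

We write $c(N,p)$ for the number of permutations of $N$ letters with $p$
cycles. The multilinear part of $L_N$ has dimension $(N-1)!$. Therefore the
multilinear part of the symmetric power $S^p(L_N)$ has dimension $c(N,p)$.

\subsection{A lower bound in genus two}

\subsubsection{The model}
Let $\Theta$ be the graph with two vertices joined by three edges. Its
automorphism group is $S_3\times S_2$. On $E=H^1(\Theta;\Q)$, the group
$S_3$ acts by its two-dimensional irreducible representation and $S_2$ acts
by $-1$. Let $\chi$ be the character equal to the sign on $S_3$ and trivial
on $S_2$. We take $m\geq4$ and use two known results.

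First, by \cite{BCGY}, $W_0H_c^{m+2}(\CM_{2,m};\Q)$ is the $\chi$-isotypic
part of $H_c^{m-1}(\mathrm{Conf}_m(\Theta);\Q)$. Second, by \cite{GH}, the
latter group has a filtration, natural under homotopy equivalences of
graphs, whose associated graded is the multilinear part of the kernel of the
adjoint action
\begin{equation}\label{=model}
\bigoplus_{p\geq0}\Big(V_m\otimes S^p(L_m\otimes E)\longrightarrow
S^p(L_m\otimes E)\Big).
\end{equation}
Since $S_3\times S_2$ is finite, $\dim\CH_{2,m}$ is the dimension of the
multilinear $\chi$-isotypic part of this kernel.

\subsubsection{The estimate}
Taken as a whole, the target of (\ref{=model}) is larger than the source.
The point is that the opposite holds for each $p$ somewhat smaller than
$\log m$.

For even $p\geq2$, the multiplicity of $\chi$ in $E^{\otimes p}$ is
$\mu_p=(2^p+2)/6$. The relevant parts of the source and of the target have
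dimensions $\mu_p\,m\,c(m-1,p)$ and $\mu_p\,c(m,p)$. Put $N=m-1$. From the
recursion $c(m,p)=N\,c(N,p)+c(N,p-1)$, we obtain
\begin{equation}\label{=lower}
\dim\CH_{2,m}\geq\frac{2^p+2}6\,\big(c(N,p)-c(N,p-1)\big).
\end{equation}
For $p=2$ the right hand side is
$(m-2)!\,(\frac12+\dots+\frac1{m-2})$, which is positive. (Its values
$1,5,26$ for $m=4,5,6$ are the exact dimensions, as listed in \cite{BCGY}.)

By \cite{Hw}, we have uniformly for $1\leq p\leq\log N$
\[ c(N,p)=(N-1)!\,\frac{(\log N)^{p-1}}{(p-1)!}
\left(\frac1{\Gamma\big(1+\frac{p-1}{\log N}\big)}+o(1)\right). \]
Fix $0<\tau<1$, and take $p$ even with $p=\tau\log N+O(1)$. Then
$c(N,p-1)/c(N,p)$ tends to $\tau$, and by Stirling's formula
$c(N,p)=(N-1)!\,N^{\tau(1-\log\tau)+o(1)}$. Thus (\ref{=lower}) gives
\[ \dim\CH_{2,m}\geq(N-1)!\;N^{\tau(1+\log2-\log\tau)+o(1)}. \]
Letting $\tau$ tend to $1$ proves the first statement of Theorem
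\ref{genus-two}.

\subsection{An upper bound for associators}
Let $X_r\subset\CH_{2,r}$ be the space of $S_r$-invariant $\xi$ such that
$\xi[x+y]-\xi[x]-\xi[y]$ is equal to $s_2(\nu(\psi))$, for some $\psi\in\grt$
of weight $r+1$ with $\nu(\psi)\in\kv_2$. By Proposition \ref{depth}, $\xi$
depends only on the part of $\psi$ of degree two in $y$. This part is a
combination of the $[e_i,e_j]$ with $i<j$ and $i+j=r-1$. Hence
\begin{equation}\label{=X}
\dim X_r\leq r/2 .
\end{equation}
Let $B_n\subset\CH_2(V_n)$ be the span of all $\xi(\ell_1,\dots,\ell_r)$,
with $r\geq1$, $\xi\in X_r$ and $\ell_i\in L_n$.

\begin{lemma}\label{B}
We have $s_2(\ga_n)\subset B_n$.
\end{lemma}

\begin{proof}
The map $s_2$ vanishes on $\gt_n$. It sends the other generators of $\ga_n$
into $B_n$, by Proposition \ref{depth} and compatibility with substitutions.

Let $u,v\in\kv_n$, and choose lifts with $\delta\hat u$ and $\delta\hat v$
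in $\CC_{\geq2}(n)$. Then $[\hat u,\hat v]$ is a lift of $[u,v]$, and
\[ \delta[\hat u,\hat v]=[\delta\hat u,\hat v]+[\hat u,\delta\hat v]
\in\CC_{\geq2}(n). \]
The two-loop part of $[\hat u,\delta\hat v]$ is obtained by joining one hair
of the tree part of $\hat u$ to one hair of the two-loop part of
$\delta\hat v$. If $u=(a_1,\dots,a_n)$, this grafts $[x_i,a_i]$ on each hair
$x_i$ in turn. So, up to signs, the two terms of $s_2([u,v])$ are
$u\cdot s_2(v)$ and $v\cdot s_2(u)$. Since $B_n$ is stable under
derivations, $s_2^{-1}(B_n)$ is a Lie subalgebra of $\kv_n$.
\end{proof}

For $\xi\in X_r$, the map $(\ell_i)\mapsto\xi(\ell_1,\dots,\ell_r)$ is
symmetric. By Lemma \ref{inner}, it factors through the coinvariants of
$S^r(L_m)$ under the adjoint action. In a multilinear product
$\ell_1\cdots\ell_r$, the factor which contains $x_m$ is a combination of
monomials $\ad x_{i_1}\cdots\ad x_{i_s}(x_m)$. In the coinvariants, the
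operators $\ad x_i$ can be moved onto the remaining factors. The multilinear
part of the coinvariants is therefore spanned by the multilinear part of
$x_m\cdot S^{r-1}(L_{m-1})$, and has dimension at most $c(m-1,r-1)$.

The mean number of cycles of a permutation of $m-1$ letters is
$1+\frac12+\dots+\frac1{m-1}\leq1+\log m$. Using (\ref{=X}), we get
\[ \dim(B_m\cap\CH_{2,m})\leq\sum_r\frac r2\,c(m-1,r-1)
\leq(m-1)!\,\Big(1+\frac12\log m\Big). \]
With Lemma \ref{B}, this proves the second statement of Theorem
\ref{genus-two}. \qed

\subsection{End of proof of Theorem \ref{main}}

\subsubsection{Weight five}
The elements $\sigma_3$ and $\sigma_5$ have depth one. By Proposition
\ref{depth}, their images do not lie in $\kv_2$. Hence $\ga_n$ and $\gt_n$
agree in weights at most $5$. By Lemma \ref{example}, $\omega$ lies in
$\kv_4$ but not in $\ga_4$. For $n>4$ it does not lie in $\ga_n$ either,
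since setting $x_5,\dots,x_n$ equal to $0$ maps $\ga_n$ to $\ga_4$.

\subsubsection{The leading term in $n$}
Let $Q_{k,j}$ and $A_{k,j}$ be the components with full support of
$(\kv_j/\gt_j)_k$ and $(\ga_j/\gt_j)_k$. The decomposition according to
support gives
\[ \dim(\kv_n/\gt_n)_k=\sum_j\binom nj\dim Q_{k,j},\qquad
\dim(\ga_n/\gt_n)_k=\sum_j\binom nj\dim A_{k,j}. \]
A non-zero element of $Q_{k,j}$ has a genus $g\geq2$. Its symbol has degree
$k+1-g$ and involves all $j$ letters. Hence $Q_{k,j}=0$ for $j\geq k$. For
$j=k-1$, the genus must be $2$ and the symbol must be multilinear. By
Theorem \ref{symbol}, $s_2$ is therefore an isomorphism
\begin{equation}
Q_{k,k-1}\simeq\CH_{2,k-1}.
\end{equation}
It sends $A_{k,k-1}$ into $s_2(\ga_{k-1})\cap\CH_{2,k-1}$.

By Theorem \ref{genus-two}, $Q_{k,k-1}\neq0$ for $k\geq5$. So the first
polynomial has degree exactly $k-1$, and
\[ \rho_k=\frac{\dim A_{k,k-1}}{\dim Q_{k,k-1}}
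\leq\frac{1+\frac12\log k}{k^{\log2-o(1)}}=k^{-\log2+o(1)}. \]
Theorem \ref{main} is proved. \qed

\begin{thebibliography}{BCGY}

\bibitem[AKKN]{AKKN} A. Alekseev, N. Kawazumi, Y. Kuno, F. Naef, {\em The
Goldman-Turaev Lie bialgebra in genus zero and the Kashiwara-Vergne
problem}, Adv. Math. 326 (2018), 1--53.

\bibitem[AM]{AM} A. Alekseev, E. Meinrenken, {\em On the Kashiwara-Vergne
conjecture}, Invent. Math. 164 (2006), 615--634.

\bibitem[AT]{AT} A. Alekseev, C. Torossian, {\em The Kashiwara-Vergne
conjecture and Drinfeld's associators}, Ann. of Math. 175 (2012), 415--463.

\bibitem[AST]{AST} M. Andler, S. Sahi, C. Torossian, {\em Convolution of
invariant distributions: proof of the Kashiwara-Vergne conjecture},
arXiv:math/0104100.

\bibitem[BCGY]{BCGY} C. Bibby, M. Chan, N. Gadish, C. H. Yun, {\em Homology
representations of compactified configurations on graphs applied to
$\CM_{2,n}$}, Experimental Mathematics (2023).

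\bibitem[CGP]{CGP} M. Chan, S. Galatius, S. Payne, {\em Topology of moduli
spaces of tropical curves with marked points}, in Facets of algebraic
geometry, Vol. I, London Math. Soc. Lecture Note Ser. 472, 2022.

\bibitem[CFP]{CFP} T. Church, B. Farb, A. Putman, {\em The rational
cohomology of the mapping class group vanishes in its virtual cohomological
dimension}, Int. Math. Res. Not. (2012).

\bibitem[Dr]{Dr} V. Drinfeld, {\em On quasitriangular quasi-Hopf algebras
and on a group that is closely connected with
$\mathrm{Gal}(\overline{\Q}/\Q)$}, Leningrad Math. J. 2 (1991), 829--860.

\bibitem[Fe1]{Fe1} M. Felder, {\em Internally connected graphs and the
Kashiwara-Vergne Lie algebra}, Lett. Math. Phys. 108 (2018).

\bibitem[Fe2]{Fe2} M. Felder, {\em Filtrations on graph complexes and the
Grothendieck-Teichm\"uller Lie algebra in depth two}, Selecta Math. 24
(2018).

\bibitem[GH]{GH} N. Gadish, L. Hainaut, {\em Configuration spaces on a wedge
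of spheres and Hochschild-Pirashvili homology}, Ann. H. Lebesgue 7 (2024).

\bibitem[Ha]{Ha} J. Harer, {\em The virtual cohomological dimension of the
mapping class group of an orientable surface}, Invent. Math. 84 (1986),
157--176.

\bibitem[Hw]{Hw} H.-K. Hwang, {\em Asymptotic expansions for the Stirling
numbers of the first kind}, J. Combin. Theory Ser. A 71 (1995), 343--351.

\bibitem[KV]{KV} M. Kashiwara, M. Vergne, {\em The Campbell-Hausdorff
formula and invariant hyperfunctions}, Invent. Math. 47 (1978), 249--272.

\bibitem[KM]{KM} H. Kawamura, T. Maesaka, {\em Kashiwara-Vergne relation for
multiple zeta values}, arXiv:2611.37319.

\bibitem[Ko]{Ko} M. Kontsevich, {\em Operads and motives in deformation
quantization}, Lett. Math. Phys. 48 (1999), 35--72.

\bibitem[KS]{KS} Y. Kuno, M. Sato, {\em On the 2-loop part of the Johnson
cokernel}, preprint, 2025.

\bibitem[LV]{LV} P. Lambrechts, I. Voli\'c, {\em Formality of the little
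$N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

\bibitem[MSS]{MSS} S. Morita, T. Sakasai, M. Suzuki, {\em Abelianizations of
derivation Lie algebras of the free associative algebra and the free Lie
algebra}, Duke Math. J. 162 (2013).

\bibitem[NW1]{NW1} F. Naef, T. Willwacher, {\em Numerical computation of
linearized KV and the Deligne-Drinfeld and Broadhurst-Kreimer conjectures},
preprint, 2025.

\bibitem[NW2]{NW2} F. Naef, T. Willwacher, {\em The Johnson homomorphism,
embedding calculus and graph complexes}, preprint, 2025.

\bibitem[OAI]{OAI} OpenAI, {\em The Deligne-Drinfeld conjecture}, preprint,
github.com/openai/math, 2026.

\bibitem[SW]{SW} P. \v Severa, T. Willwacher, {\em Equivalence of
formalities of the little discs operad}, Duke Math. J. 160 (2011), 175--206.

\bibitem[Wi]{Wi} T. Willwacher, {\em The Deligne-Drinfeld conjecture after
OpenAI}, arXiv:2610.15592.

\end{thebibliography}

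\end{document}
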